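\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\artanh}{artanh}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\title{Rigidity of Disclination Lines in Landau--de Gennes Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
\noindent We study energy--minimizing defect cores in the 3D Landau--de Gennes theory, at every temperature below supercooling and without symmetry or growth assumptions. We prove that an entire minimizer is a constant, a point--defect core, or exactly the straight, radially symmetric half--degree disclination. The interior structure of the disclinations of arbitrary minimizers follows.
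\end{abstract}
\tableofcontents

\section{Introduction}

The Landau--de Gennes (LdG) theory describes a nematic liquid crystal by a field $Q$ of symmetric traceless $3\times3$ matrices. Let $\lambda_1\le\lambda_2\le\lambda_3$ be its eigenvalues. Three situations occur.
\begin{enumerate}
\item[(1).] If $\lambda_2<\lambda_3$, the unit eigenvector $n$ of $\lambda_3$ is defined up to sign. It is the director.
\item[(2).] If $\lambda_1<\lambda_2=\lambda_3$, then $Q$ is negative uniaxial and has no director.
\item[(3).] If $\lambda_1=\lambda_2=\lambda_3$, then $Q=0$ is isotropic.
\end{enumerate}
We call $\D=\{\lambda_2=\lambda_3\}$ the disclination set of $Q$.

\subsection{Core problem and some existing works}

In the one--constant approximation the energy is
\begin{equation}\label{E}
E(Q;\Omega)=\int_\Omega \frac12|\nabla Q|^2+W(Q),\qquad W=-\frac{a^2}2|Q|^2-\frac{b^2}3\operatorname{tr}Q^3+\frac{c^2}4|Q|^4+\text{const},
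\end{equation}
where $a,b,c>0$ and $\min W=0$. Tai--Yu \cite{TY} constructed axially symmetric equilibria with two kinds of disclinations: half--degree rings, and strength--one segments with isotropic end points. See also \cite{DMP}. We ask which disclination patterns a minimizer can have when no symmetry is imposed. Magnifying minimizers to the scale of the core produces \emph{entire minimizers}, that is, maps in $H^1_{\rm loc}(\R^3)$ which minimize $E$ under compactly supported perturbations. The problem is to describe them.

When the energy grows linearly, the far field is well understood \cite{MZ,NZ,GZ}. For line defects, Canevari \cite{C17} proved that the energy concentrates on straight segments. Uniform estimates and the minimality of the segments are in \cite{FWW,CFW}. These results do not determine the director near a segment, nor $Q$ in its core. The expected core is the radial biaxial profile computed by Schopohl--Sluckin \cite{SS}. In the plane it was constructed in \cite{DRSZ} and shown to be stable in \cite{INSZ}.

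For the complex Ginzburg--Landau energy, Mironescu \cite{Mi} classified planar minimizers, and Sandier--Shafrir \cite{SaS} found the energy gap in $\R^3$. Recently Liu--Zhao \cite{LZ} proved that nonconstant minimizers with natural energy growth are planar vortices up to dimension four. See \cite{DHP} for the self--dual magnetic model. In the Ginzburg--Landau problem the far field is governed by a harmonic phase. In the LdG theory it is a harmonic map into $\R P^2$, and a point singularity could sit on the line.

\subsection{Normalized energy and straight disclinations}

After rescaling $x$ and $Q$ we have, for some $A>0$ and with $\alpha=1+A$,
\[
W=-\frac A2|Q|^2-\frac{\sqrt6}3\operatorname{tr}Q^3+\frac\alpha4|Q|^4+\text{const}.
\]
It vanishes nondegenerately on $\mathscr N=\{Q[n]:|n|=1\}\simeq\R P^2$, where $Q[n]=\sqrt{3/2}\,(n\otimes n-\mathrm I/3)$. Note that $|\nabla Q[n]|^2=3|\nabla n|^2$. Let $(\rho,\theta,z)$ be cylindrical coordinates, and let $l_z$ be the $z$--axis. Put
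\[
n_0=\Big(\cos\frac\theta2,\ \sin\frac\theta2,\ 0\Big),\qquad m_0=e_z\times n_0,
\]
\begin{equation}\label{U}
U=\frac{F(\rho)}{\sqrt2}\,(n_0\otimes n_0-m_0\otimes m_0)+\frac{G(\rho)}{\sqrt6}\,(\mathrm I-3e_z\otimes e_z).
\end{equation}
Here $(F,G)$ is the unique profile given by Proposition \ref{planar}. It satisfies $F(0)=0$, $F'(0)>0$, $G>0$, and it tends to $(\sqrt3/2,1/2)$ at infinity.

\begin{defn}
Let $O\in O(3)$ and let $T$ be a rigid motion. We call $On_0(Tx)$ a \emph{planar field} and $OU(Tx)O^\top$ a \emph{straight disclination}, with axis $T^{-1}l_z$. A \emph{point core} is an entire minimizer such that $\D$ is compact and nonempty, $E(Q;B_R)/R\to12\pi$, and every limit of $Q(Rx)$ as $R\to\infty$ has the form $Q[Ox/|x|]$.
\end{defn}

\subsection{Main results}

\begin{thm}[\bf Entire minimizers]\label{main}
For all $a,b,c>0$, every entire minimizer on $\R^3$ is one of the following:
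\begin{enumerate}
\item[$\mathrm{(1).}$] a constant in $\mathscr N$;
\item[$\mathrm{(2).}$] a point core;
\item[$\mathrm{(3).}$] a straight disclination.
\end{enumerate}
Conversely, straight disclinations are entire minimizers.
\end{thm}

Thus a minimizing line cannot bend, branch, twist, melt or carry a point defect. For bounded domains this gives the next result, in which lengths are measured in units of the core size.

\begin{thm}[\bf Structure of disclinations]\label{local}
There is $D_0=D_0(A)$, and for each $\delta>0$ there is $R_\delta$, with the following property. Let $Q$ minimize $E$ in $B_{R_\delta}(p)$ for its own boundary values, and let $p\in\D$. Then one of the following holds.
\begin{enumerate}
\item[$\mathrm{(1).}$] In $C^2(B_{1/\delta}(p))$, the field $Q$ is within $\delta$ of a straight disclination through $p$. In this ball $\D$ is a single analytic arc, and $Q$ has no isotropic point.
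\item[$\mathrm{(2).}$] $\D\cap B_{1/\delta}(p)\subset B_{D_0}(p)$.
\end{enumerate}
\end{thm}

In particular, far from the boundary, isotropic points and the split cores of \cite{TY} can only occur in isolated clusters of bounded size. We do not classify the point cores themselves. The main new ingredient of the proof is a Liouville theorem for the director.

\begin{thm}[\bf Harmonic maps around a half--degree line]\label{outer}
Let $n\in H^1_{\rm loc}(\R^3\setminus l_z;\R P^2)$ be non--orientable around $l_z$, and let it minimize the Dirichlet energy on compact subsets of $\R^3\setminus l_z$. Then $n=On_0$ for a constant rotation $O$.
\end{thm}

\subsection{Main ideas and methodology}

\subsubsection{Cones along a line}
Theorem \ref{outer} reduces to $0$--homogeneous maps. Nonplanar homogeneous harmonic maps do exist. They are the Gauss maps of the bubbletons of constant mean curvature theory \cite{SW}. A trace formula for the sinh--Gordon equation, of the kind described in \cite{FT}, shows that their renormalized energy is at least $16\sqrt2\,\pi>71$. We then adapt the M\"obius competitors of Brezis--Coron--Lieb \cite{BCL}, letting the centre of the M\"obius map turn with $\theta$. This bounds the same energy of a minimizing cone by $70$.

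\subsubsection{Uniqueness of the cross section}
If there were two planar cores, a line could pass from one to the other. We exclude this by rearranging the eigenvalues. Murakami \cite{Mu} treated magnetic vortices by selecting one zero, rearranging the modulus, and paying for the phase with the P\'olya--Szeg\H o deficit. Section 5 carries out this strategy for $\R P^2$--valued directors.

\subsubsection{Excess decay}
We join two well--chosen points of $\D$ by a spindle, and inside it we exchange $Q$ with a straight disclination. This bounds the derivative of $Q$ along the chord by quantities measured outside the core. We never linearize inside the core.

\subsection{Notations}
\begin{itemize}
\item $B_r(p)$ is a ball in $\R^3$ and $D_r$ is a disk in $\R^2$. The sign $\lesssim$ hides a constant depending on $A$, and in Sections 4--6 also on the minimizer $Q$.
\item Directors with the same monodromy are lifted to the same double cover, where they can be added. Around $l_z$ this means $n(\theta+2\pi)=-n(\theta)$.
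\item $X(p,r)=\big(r^{-1}\int_{B_r(p)}|\p_zQ|^2\big)^{1/2}$.
\end{itemize}

\section*{Part I: Director fields far from the core}
\addcontentsline{toc}{section}{Part I: Director fields far from the core}

\section{Blow--down limits}

We often glue directors by interpolating linearly and then applying the following form of the projection of Hardt--Kinderlehrer--Lin \cite{HKL}.

\begin{lem}\label{proj}
Let $n_*$ be a unit field and $m$ an $\R^3$--valued field, both of class $H^1$ and with the same monodromy. There is a unit $H^1$ field $\Pi m$, equal to $m/|m|$ where $|m|\ge1/2$, such that
\[
\int_{\{|m|<1/2\}}|\nabla\Pi m|^2\lesssim\int_{\{|m|<1/2\}}|\nabla m|^2+|\nabla n_*|^2 .
\]
\end{lem}
\begin{proof}[\bf Proof]
Let $a=sOn_*$, with the constants $(s,O)$ random, so that each $a(x)$ is uniformly distributed in $B_{1/4}$. Where $|m|<1/2$, project $m$ from $a$ onto $\p B_{1/2}$ and normalize. The gradient is $\lesssim(|\nabla m|+|\nabla n_*|)/|m-a|$, and $|m-a|^{-2}$ has bounded expectation.
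\end{proof}

An entire minimizer solves $\Delta Q=\nabla W(Q)$ and is analytic. Since $\frac12\Delta|Q|^2\ge|Q|^2(|Q|-1)(\alpha|Q|+A)$, the Keller--Osserman bound gives $|Q|\le1$. Hence all derivatives of $Q$ are bounded. Also $[Q,\Delta Q]=0$, so
\begin{equation}\label{noether}
\operatorname{div}[Q,\nabla Q]=0 .
\end{equation}
In Appendix A.1 we prove that
\begin{equation}\label{growth}
E(Q;B_R(p))\lesssim R\log R\qquad\text{for all $p$ and all }R\ge2 .
\end{equation}

\begin{prop}\label{blow}
Let $Q_j$ be entire minimizers, let $R_j\to\infty$, and put $\widetilde Q_j(x)=Q_j(R_jx)$ and $\kappa=3\pi/4$. Along a subsequence, there is a set $\Gamma$, either empty or a straight line with direction $e$, such that the following hold.
\begin{enumerate}
\item[$\mathrm{(1).}$] The measures $\big(\frac12|\nabla\widetilde Q_j|^2+R_j^2W(\widetilde Q_j)\big)/\log R_j$ converge to $\kappa\,\mathscr H^1|_\Gamma$. The measures $\p_i\widetilde Q_j\cdot\p_k\widetilde Q_j/\log R_j$ converge to $\kappa(\delta_{ik}-e_ie_k)\mathscr H^1|_\Gamma$.
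\item[$\mathrm{(2).}$] Off $\Gamma$ the rescaled energies are locally bounded, and $\widetilde Q_j\to Q[n]$ in $H^1_{\rm loc}$. The map $n$ is non--orientable around $\Gamma$ and minimizing on compact subsets of $\R^3\setminus\Gamma$.
\item[$\mathrm{(3).}$] Near regular points of $n$ the convergence is smooth. There $\widetilde Q_j-Q[n_j]=O(R_j^{-2})$ in every $C^k$, where $n_j$ is the director of $\widetilde Q_j$.
\end{enumerate}
\end{prop}
\begin{proof}[\bf Proof]
By \eqref{growth} we may apply \cite[Theorem 1 and Proposition 2]{C17} and the clearing--out property proved there. They give the first limit in (1), and (2) with minimality on balls. In these results $\Gamma$ is a stationary, locally finite union of segments, with an even number at each vertex. Smooth convergence near regular points is the interior estimate of \cite{MZ} and \cite[Section 6]{NZ}. The last claim in (3) follows from $\nabla W(\widetilde Q_j)=R_j^{-2}\Delta\widetilde Q_j$. The singular points of $n$ are isolated. So (3) lets us glue any competitor to $\widetilde Q_j$ along a surface avoiding them, which gives minimality on compact sets.

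Appendix A.2 shows that $\Gamma$ is empty or a line. Let $M$ be the limit of the second family of measures in (1). The limiting stress tensor $M-\kappa\,\mathrm I\,\mathscr H^1|_\Gamma$ is symmetric, divergence free and carried by a line. Hence it equals $-\kappa'e\otimes e\,\mathscr H^1|_\Gamma$. The inequalities $M\ge0$ and $\operatorname{tr}M\le2\kappa\mathscr H^1|_\Gamma$ force $\kappa'=\kappa$.
\end{proof}

We say that $Q$ is of \emph{line type} if $\Gamma\ne\emptyset$ for every blow--down of the fixed map $Q$.

\begin{lem}\label{dich}
An entire minimizer which is not of line type is a constant or a point core.
\end{lem}
\begin{proof}[\bf Proof]
The ratio $E(Q;B_R)/R$ is nondecreasing and is bounded along a sequence. So it has a finite limit. By the monotonicity formula \cite{MZ}, the potential does not contribute to this limit, and every blow--down is a homogeneous minimizing harmonic map. By \cite{BCL} it is a constant or $Q[Ox/|x|]$. Thus the limit is $0$ or $12\pi$. In the first case $Q$ is constant. In the second case $\D$ is bounded by Proposition \ref{blow}(3), and it is nonempty because the degree is $\pm1$.
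\end{proof}

\section{Planarity of the limiting director}

We prove Theorem \ref{outer}. For axially symmetric sets $\Omega$ define the surplus
\[
S(n;\Omega)=\int_\Omega|\nabla n|^2-\frac1{4\rho^2},
\]
integrating in $\theta$ first. Antiperiodicity gives $\int(|n_\theta|^2-\frac14)\,d\theta\ge0$. So $S\ge0$, and $S$ vanishes identically only for the fields $On_0$.

\subsection{Reduction to cones}

\begin{lem}\label{surplus}
Let $n$ be as in Theorem \ref{outer}. Then $S(n;B_R)\lesssim R$. Moreover $n$ minimizes $S$ among all fields of locally finite surplus which agree with $n$ outside a bounded set.
\end{lem}
\begin{proof}[\bf Proof]
By \cite{HKL}, $\int_{B_r(x)}|\nabla n|^2\lesssim r$ whenever $B_{2r}(x)$ misses $l_z$. Take a cutoff with gradient $\lesssim1/\rho$, equal to $1$ on $\{2\delta\le\rho\le R,\ |z|\le R\}$ and supported in $\{\delta\le\rho\le2R,\ |z|\le R+\rho\}$. On its transition set, $\int(|\nabla n|^2+\rho^{-2})\lesssim R$. Use it to glue $n_0$ into $n$ by Lemma \ref{proj}, and let $\delta\to0$. This gives the first claim. The second is proved in Appendix A.3.
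\end{proof}

Comparison with the homogeneous extension from $\p B_r$ now gives
\[
\frac d{dr}\frac{S(n;B_r)}r\ge\frac1r\int_{\p B_r}|\p_rn|^2 .
\]
By the compactness of minimizers \cite{Lu}, some sequence $n_j=n(R_j\,\cdot)$ with $R_j\to\infty$ converges in $H^1_{\rm loc}(\R^3\setminus l_z)$ to a homogeneous minimizer $n_\infty$.

Suppose that $n_\infty$ is planar. Glue it into $n_j$ with the cutoff above, for $\delta=0$ and $R=1$. The part $\rho<s$ of the transition set carries surplus $\lesssim s$, and the rest carries $o(1)$. Hence $S(n_j;B_1)\to0$, and monotonicity makes $n$ planar.

It therefore suffices to treat a homogeneous $n$. Such a map is smooth off $l_z$, since singular points are isolated \cite{SU}. Put $\Lambda=S(n;B_1)$. We must show that $\Lambda=0$.

\subsection{Energy quantization of cones}

\begin{prop}\label{quant}
$\Lambda=8\pi\sum_j\sqrt{k_j^2-1}$ for finitely many odd integers $k_j\ge3$. In particular, either $\Lambda=0$ or $\Lambda\ge16\sqrt2\,\pi$.
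\end{prop}
\begin{proof}[\bf Proof]
\textbf{Step 1. The sinh--Gordon equation.} Let $\vartheta$ be the polar angle. Write $n=v(\tau,\varphi)$ with $\tau=\frac12\log\tan\frac\vartheta2$ and $\varphi=\theta/2$. Then $v:\R\times(\R/2\pi\mathbb Z)\to\mathbb S^2$ is harmonic, $v(\tau,\varphi+\pi)=-v(\tau,\varphi)$, and $2\Lambda=\iint(|\nabla v|^2-1)$.

Since $\Lambda<\infty$, the translates of $v$ towards either end subconverge in $H^1_{\rm loc}$, hence smoothly, to unit speed great circles. So the Hopf differential is bounded, and therefore constant:
\[
|v_\varphi|^2-|v_\tau|^2=1,\qquad v_\varphi\cdot v_\tau=0 .
\]
Thus $v_\varphi=\cosh\omega\;t$ and $v_\tau=\sinh\omega\;v\times t$ for a unit tangent field $t$ and a smooth function $\omega$. The structure equations give
\begin{equation}\label{sG}
\Delta\omega+\sinh\omega\cosh\omega=0,\qquad\omega(\tau,\varphi+\pi)=-\omega(\tau,\varphi),\qquad\Lambda=\iint\sinh^2\omega .
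\end{equation}
Let $v^h$ consist of the Fourier modes $|k|\ge3$ of $v$. Put $N=\int|v^h|^2d\varphi$ and $m=\int\sinh^2\omega\,d\varphi$. Then $m=\int(|v_\varphi|^2-|v|^2)\,d\varphi\ge8N$. For large $|\tau|$, the harmonic map equation gives
\[
N''\ge2m-4\int\sinh^2\omega\;v\cdot v^h\,d\varphi\ge m\ge8N .
\]
Hence $N$, and then $\omega$ with all its derivatives, decay exponentially. Multiplying \eqref{sG} by $\omega_\tau$ also gives
\begin{equation}\label{ham}
\int(\omega_\varphi^2-\omega_\tau^2)\,d\varphi=\int\sinh^2\omega\,d\varphi .
\end{equation}

\noindent\textbf{Step 2. The transmission coefficient.} Let $\xi=\varphi+i\tau$, and let $\sigma_1,\sigma_3$ be the Pauli matrices. By \eqref{sG}, the system
\begin{equation}\label{lax}
\psi_\xi=\Big(\frac i{4\lambda}\sigma_3+\omega_\xi\sigma_1\Big)\psi,\qquad\psi_{\bar\xi}=\frac{i\lambda}4\sigma_3e^{-2\omega\sigma_1}\psi
\end{equation}
is compatible for every $\lambda\ne0$. Put $k=(\lambda^{-1}+\lambda)/2$ and $\zeta=(\lambda^{-1}-\lambda)/4$. The $\varphi$--equation is $\psi_\varphi=P\psi$, where $P\to\frac{ik}2\sigma_3$ at both ends. The $\tau$--equation is
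\[
\psi_\tau=(-\zeta\sigma_3+B)\psi,\qquad B=i\omega_\xi\sigma_1+\frac\lambda4\sigma_3\big(e^{-2\omega\sigma_1}-\mathrm I\big).
\]
On $H=\{0<|\lambda|\le1,\ \operatorname{Re}\lambda\ge0\}$ we have $\operatorname{Re}\zeta\ge0$, with equality on the boundary. For each $\varphi$, a Volterra iteration gives a unique solution $\psi=e^{\zeta\tau}(x,y)^\top$ of the $\tau$--equation with $(x,y)\to(0,1)$ as $\tau\to-\infty$. The functions $x,y$ are bounded uniformly in $\lambda$. The limit $a(\lambda)=y(+\infty)$ is continuous on $H$ and holomorphic inside.

Compatibility and uniqueness give $\psi_\varphi=(P+ik/2)\psi$. So $a$ does not depend on $\varphi$. If $\operatorname{Re}\zeta=0$, or if $a(\lambda)=0$, the limit $b=\lim_{\tau\to\infty}e^{\zeta\tau}\psi_1$ exists and satisfies $b_\varphi=ikb$. Antiperiodicity gives $\psi(\varphi+\pi)=-\sigma_3\psi(\varphi)$, so $b(\varphi+\pi)=-b(\varphi)$. Hence $b=0$ unless $k$ is an odd integer. This has three consequences.
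\begin{itemize}
\item At an interior zero of $a$ we have $b\ne0$. So $\lambda=k-\sqrt{k^2-1}$ with $k\in\{3,5,\dots\}$.
\item On the imaginary segment, the transfer matrix from $-\infty$ to $+\infty$ is triangular with diagonal $(1/a,a)$. Conjugation by $\sigma_1$ changes $\lambda$ into $-\lambda$ in \eqref{lax}. So $a(\lambda)a(-\lambda)=1$ there.
\item For $|\lambda|=1$, the equation for $e^{-\omega\sigma_1/2}\psi$ is skew--Hermitian. So $|a|=1$ on the arc.
\end{itemize}

\noindent\textbf{Step 3. The trace formula.} We have
\[
x=\int_{-\infty}^\tau e^{-2\zeta(\tau-s)}(B_{11}x+B_{12}y)\,ds,\qquad y'=B_{21}x-\frac\lambda2\,y\sinh^2\omega .
\]
An integration by parts gives $x=O(\lambda)$, and then $y=1+O(\lambda)$, as $\lambda\to0$ in $H$. Along the real axis, $x/\lambda\to2i\omega_\xi$ boundedly. Therefore
\[
a(\lambda)=1-\lambda\int\Big(2\omega_\xi^2+\frac12\sinh^2\omega\Big)d\tau+o(\lambda)\qquad\text{as }\lambda\downarrow0 .
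\]
The rule $a(-\lambda)=1/a(\lambda)$ extends $a$ meromorphically to the unit disk, with $a(0)=1$ and with $|a|=1$ on the circle. Averaging the expansion in $\varphi$ and using \eqref{ham}, we get $\operatorname{Re}a'(0)=-\Lambda/2\pi$. On the other hand, if $\lambda_j$ are the zeros of $a$, then
\[
a(\lambda)=\prod_j\frac{(\lambda_j-\lambda)(1+\lambda_j\lambda)}{(1-\lambda_j\lambda)(\lambda_j+\lambda)},\qquad a'(0)=-2\sum_j(\lambda_j^{-1}-\lambda_j)=-4\sum_j\sqrt{k_j^2-1}.\qedhere
\]
\end{proof}

\subsection{Upper bound for minimizing cones}

\begin{prop}\label{upper}
$\Lambda<16\sqrt2\,\pi$.
\end{prop}
\begin{proof}[\bf Proof]
\textbf{Step 1. Comparison map.} For $|a|<1$, the formula
\[
M_a(v)=a+(1-|a|^2)\frac{v+a}{|v+a|^2}
\]
defines a conformal map of $\mathbb S^2$, and $M_{-a}(-v)=-M_a(v)$. For $|a|=1$ put $M_a\equiv a$. Let $t=t(\rho,z)\in[0,1]$ equal $1$ exactly on $\overline{B_1}$. Our competitor is
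\[
n'=M_{tOn_0}(n),
\]
with $O$ uniformly distributed in $SO(3)$. It is antiperiodic, and it is planar in $B_1$.

Fix a point where $t<1$, and average $|\nabla n'|^2$ over $O$. The squared conformal factor has mean $1$, because $M_a$ preserves the total area. The mixed terms have mean $0$, by rotational symmetry about $n$ and about $On_0$. Hence
\begin{equation}\label{mean}
\mathbb E|\nabla n'|^2=|\nabla n|^2+c_1(t)|\nabla t|^2+\frac{c_2(t)}{4\rho^2}.
\end{equation}
To compute $c_1$ and $c_2$, use a stereographic coordinate $w$ centred at $On_0$. Then $M$ is $w\mapsto lw$ with $l=\frac{1-t}{1+t}$, and $s=|w|^2$ has law $(1+s)^{-2}ds$. Moving the centre with unit speed moves the image with velocity $\frac12(1-l)(1-lw^2)$. Thus
\begin{align*}
c_1&=\frac4{(1-t^2)^2}\int_0^\infty\frac{4l^2s\,ds}{(1+l^2s)^2(1+s)^2}=\frac2{t^2}\Big(\frac{1+t^2}t\artanh t-1\Big)=\sum_{j\ge1}\frac{8j\,t^{2j-2}}{4j^2-1},\\
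c_2&=(1-l)^2\int_0^\infty\frac{(1+l^2s^2)\,ds}{(1+l^2s)^2(1+s)^2}=1+t^2-\frac{(1-t^2)^2}t\artanh t\le\frac83t^2 .
\end{align*}
The last inequality holds because all Taylor coefficients after $\frac83t^2$ are negative.

Put $\sigma(t)=\int_0^t\sqrt{c_1}$. Since $c_1\ge8/3$, we have $c_2\le\sigma^2$. Moreover
\[
\sigma(1)^2\le\int_0^1c_1=\sum_{j\ge1}\Big(\frac2{(2j-1)^2}+\frac2{4j^2-1}\Big)=\frac{\pi^2}4+1 .
\]
Write $\sigma(t)=\sigma(1)u$. For almost every $O$, the traces of $n'$ on the two sides of $\p B_1$ agree. So Lemma \ref{surplus} and \eqref{mean} give
\begin{equation}\label{cap}
\Lambda\le\Big(1+\frac{\pi^2}4\Big)\int_{\R^3\setminus B_1}|\nabla u|^2+\frac{u^2}{4\rho^2}.
\end{equation}
This holds for compactly supported $u$, and by truncation for $u=O(1/|x|)$.

\noindent\textbf{Step 2. Choice of $u$.} In $B_1$ use the bipolar coordinates
\[
(\rho,z)=\frac{(\sin\chi,\ \sinh\eta)}{\cosh\eta+\cos\chi},\qquad0<\chi<\frac\pi2,\quad\eta\in\R .
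\]
Let $T=\tan(\chi/2)$, and let $u$ be the Kelvin transform of $\sqrt T$. The integral in \eqref{cap} equals $4\pi$ plus the same integral for $\sqrt T$ over $B_1$. Since $\int\rho\,d\eta=2\chi$, it equals
\[
4\pi+2\pi\int_0^{\pi/2}\frac{\chi T}{\sin^2\chi}\,d\chi=4\pi+2\pi\int_0^1\frac{1+T^2}T\arctan T\,dT=2\pi\Big(\frac32+\frac\pi4+\mathrm G\Big).
\]
Here $\mathrm G=0.9159\ldots$ is Catalan's constant. Therefore $\Lambda/2\pi<3.468\times3.202<11.11<8\sqrt2$.
\end{proof}

Propositions \ref{quant} and \ref{upper} give $\Lambda=0$. This proves Theorem \ref{outer}.

\section{Director field near a disclination}

In this section $Q$ is of line type, and $n$ is its director.

\begin{lem}\label{flat}
Let $p_j\in\D$ and $r_j\to\infty$. Every blow--down of $Q(p_j+r_jx)$ is a planar field whose axis $\Gamma$ passes through $0$. The convergence is smooth off $\Gamma$.
\end{lem}
\begin{proof}[\bf Proof]
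If $\Gamma\ne\emptyset$, this follows from Theorem \ref{outer} and Proposition \ref{blow}(3). So $\Theta(p,r)=E(Q;B_r(p))/(r\log r)$ can only accumulate at $0$ or $2\kappa$ along such sequences. For fixed $p$ it tends to $2\kappa$. If $\Theta(p_j,r_j)\to0$, then $\Theta(p_j,r_j')=\kappa$ for some $r_j'>r_j$, which is impossible.
\end{proof}

By non--orientability, every point of $\Gamma$ is a limit of points of the rescaled sets $\D$. Put $\nu=Q-Q[n]$ and $d=\dist(\cdot,\D)$. Lemma \ref{flat}, Proposition \ref{blow}(3) and $[Q,\Delta Q]=0$ show that, where $d$ is large,
\begin{equation}\label{est}
|\nabla^kn|\lesssim d^{-k},\qquad|\nabla^k\nu|\lesssim d^{-2-k},\qquad\big|\nabla^k(\Delta n+|\nabla n|^2n)\big|\lesssim d^{-4-k}.
\end{equation}

\begin{lem}\label{tip}
There are $\eps_0,M_0>0$ such that the following holds in any coordinates with $0\in\D$. Assume that $X(0,r)\le\eps\le\eps_0$ for $M_0\le r\le4R$. Let $y(r)$ be the $L^2(d\theta)$ norm of $\rho\,\p_\rho n$ on the circle $\{\rho=r,\ z=0\}$. Then $d\gtrsim\rho$ on $\{M_0\le\rho\le R,\ |z|\le2\rho\}$, and
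\begin{equation}\label{y}
y(r)\le y(R)+C(\eps+r^{-3/4})\qquad\text{for }M_0\le r\le R .
\end{equation}
For $2M_0\le r\le R/4$ there is a rotation $O_r$ such that, on $\{r\le\rho\le2r,\ |z|\le2\rho\}$,
\begin{equation}\label{dev}
|n-O_rn_0|+\rho|\nabla(n-O_rn_0)|\lesssim y(R)+\eps+r^{-3/4}.
\end{equation}
\end{lem}
\begin{proof}[\bf Proof]
Take $\eps_0$ small and $M_0$ large. By Lemma \ref{flat}, at each of these scales $n$ is as close as we wish to a planar field with axis $l_z$. This gives $d\gtrsim\rho$. Differentiate the equation in \eqref{est} with respect to $z$. Interior estimates give
\begin{equation}\label{dz}
\rho^{k+1}|\nabla^k\p_zn|\lesssim\eps+\rho^{-2}\qquad\text{for }|z|\le2\rho .
\end{equation}
On the plane $z=0$, with $\tau=\log\rho$, we therefore have
\begin{equation}\label{slice}
n_{\tau\tau}+n_{\theta\theta}+(|n_\tau|^2+|n_\theta|^2)n=h,
\end{equation}
where $h$ and its derivatives are $O(\eps+\rho^{-2})$.

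Put $V=n_\tau$ and $\Phi=\int n\times V\,d\theta$. Integrate \eqref{noether} over $\{\rho<r\}$ against a cutoff in $z$ of width $r$. The $z$--average of the lateral flux is $\lesssim r^{-2}\int_{B_{2r}}|\p_zQ|\lesssim\eps$. With \eqref{est} and \eqref{dz}, this gives $|\Phi|\lesssim\eps+\rho^{-2}$.

Differentiate \eqref{slice} in $\tau$ and multiply by $V$. Where $y>0$ we obtain
\[
y\,y_{\tau\tau}\ge\int|V_\theta|^2-|n_\theta|^2|V|^2-|V|^4+V\cdot h_\tau\;d\theta .
\]
For $n=n_0$ and $V=am_0+be_z$, the quadratic part is
\begin{equation}\label{index}
\int a_\theta^2+b_\theta^2-\frac14b^2\;d\theta,\qquad a\text{ periodic},\quad b\text{ antiperiodic}.
\end{equation}
Its kernel is $\{c\times n_0:c\in\R^3\}$, on which $\Phi$ is injective. Its other eigenvalues are at least $1$. By continuity, and since $|\Phi|\lesssim y$,
\[
y_{\tau\tau}\ge\frac23y-C(\eps+\rho^{-2}).
\]
As $(3/4)^2<2/3$, the maximum principle gives \eqref{y}.

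Elliptic estimates now bound $V$ and its derivatives by the right--hand side of \eqref{dev}. So each loop $\theta\mapsto n$ solves the geodesic equation up to this error. By \eqref{index} the planar loops form a nondegenerate critical manifold, so the loop is within the same error of one of them. Integrating $V$ and \eqref{dz} gives \eqref{dev}.
\end{proof}

\section*{Part II: Rigidity of the core}
\addcontentsline{toc}{section}{Part II: Rigidity of the core}

\section{Uniqueness of the planar core}

\begin{prop}\label{planar}
There is a unique pair $(F,G)$, with the properties listed after \eqref{U}, such that the nonconstant entire minimizers on $\R^2$ are exactly the maps $OU(x-x_0)O^\top$.
\end{prop}

\subsection{A rearrangement inequality}

Put $f_\infty=\sqrt3/2$. Let $f:\R^2\to[0,f_\infty]$ be Lipschitz and subanalytic, and let $n$ be a smooth director on $\{f>0\}$. Assume that $f=f_\infty$ and $n=n_0$ outside $D_R$. Let $F$ be the radially increasing rearrangement of $f$, and put $j=F^2/r$. Write the perimeter of $\{f\le F(r)\}$ as $2\pi\ell(r)$, and put $\delta(r)=\ell^2-r^2\ge0$.

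\begin{lem}\label{rearr}
We have
\begin{align}
\int_{D_R}|\nabla f|^2&\ge2\pi\int_0^RrF'^2\,dr+2\pi\int_0^RF'^2\,\frac\delta r\,dr,\label{PS}\\
\int_{D_R}4f^2|\nabla n|^2&\ge2\pi\int_0^R\frac{F^2}r\,dr-2\pi\int_0^R(j')_+\,\frac\delta r\,dr.\label{phase}
\end{align}
The gain in \eqref{PS} dominates the loss in \eqref{phase}, because $F'^2-j'=(F'-F/r)^2$.
\end{lem}
\begin{proof}[\bf Proof]
Inequality \eqref{PS} follows, level by level, from the coarea formula and the Cauchy--Schwarz inequality. We prove \eqref{phase}.

\noindent\textbf{Step 1. Choice of a zero.} We claim that $f$ has a zero $x_0$ such that $\oint|\nabla n|\ge\pi$ on every rectifiable Jordan curve in $\{f>0\}$ which encloses $x_0$. The argument is the uncrossing used for odd cuts in \cite{PR}.

Suppose not. Then $\{f=0\}$ is covered by finitely many polygons $P_i$, whose boundaries avoid it, with $L(P_i):=\int_{\p P_i}|\nabla n|<\pi$. We have
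\[
L(P\setminus P')+L(P'\setminus P)\le L(P)+L(P').
\]
So if two of the sets overlap, one can be replaced by their difference without increasing its $L$. After finitely many steps the sets are disjoint. Loops in $\R P^2$ shorter than $\pi$ are contractible. Hence $n$ is orientable on large circles, a contradiction.

\noindent\textbf{Step 2. Decomposition of the weight.} Put
\[
\chi(r)=\exp\Big(-\int_1^r(j'/j)_-\Big),\qquad k=j/\chi,\qquad h=r\chi,
\]
with $j'/j=0$ where $F=0$. Then $\chi$ is nonincreasing, $k(0)=0$ and $\chi k'=(j')_+$. Since $j'/j\ge-1/r$, the function $h$ is nondecreasing. As $hk=F^2$, both $h$ and $k$ are functions of the level $F>0$. Let $\widetilde h(x)$ be the value of $h$ at the level $f(x)$. Then
\[
f^2=\widetilde h\int_0^R\mathbf 1_{\{f>F(r)\}}\,k'(r)\,dr .
\]
So, with $K=\{f\le F(r)\}$ and $\gamma=2|\nabla n|$, it suffices to prove
\begin{equation}\label{level}
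\int_{D_R\setminus K}\widetilde h\gamma^2\ge2\pi\int_r^R\chi-2\pi\chi(r)\frac{\delta(r)}r .
\end{equation}

\noindent\textbf{Step 3. Parallel sets.} For all but finitely many levels, $K$ is bounded by finitely many rectifiable curves. Let $d(x)$ be the least length, counted outside $K$, of a path from $x_0$ to $x$. For almost every $t>0$, the set $\{d=t\}$ misses $K$ and separates $x_0$ from infinity. Hence $\int_{\{d=t\}}\gamma\ge2\pi$.

Passing from a connected compact set to its $t$--neighbourhood increases the boundary length by at most $2\pi t$ \cite{Sz}. Apply this between the successive times at which $\{d\le t\}$ absorbs a component of $K$. We get
\[
|K\cup\{d<t\}|\le\pi s(t)^2,\qquad s(t)^2=r^2+2\ell t+t^2 .
\]
On $\Omega=\{d<t\}\setminus K$ use $\widetilde h\gamma^2\ge2J\gamma-J^2/\widetilde h$ with $J=\chi(s(d))$. Put $S=s(t)$ and $\delta=\delta(r)$. The coarea formula and the Hardy--Littlewood inequality give
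\begin{gather*}
\int_\Omega2J\gamma\ge4\pi\int_r^S\frac{\chi(s)\,s\,ds}{\sqrt{s^2+\delta}}\ge4\pi\int_r^S\chi-2\pi\chi(r)\frac\delta r,\\
\int_\Omega J^2/\widetilde h\le2\pi\int_r^S\frac{\chi^2}h\,s\,ds=2\pi\int_r^S\chi .
\end{gather*}
For large $t$, the set $K\cup\Omega$ contains $D_R$ and has area at most $\pi S^2$. Outside $D_R$ we have $\gamma=1/|x|$, and $\widetilde h$ is constant. So $\int_{\Omega\setminus D_R}\widetilde h\gamma^2\le2\pi\int_R^S\chi$, and \eqref{level} follows.
\end{proof}

\subsection{Proof of Proposition \ref{planar}}

\textbf{Step 1. Existence and asymptotics.} Minimize $E$ on $D_R$ with boundary value $Q[n_0]$. After rescaling, a defect converges to an interior point \cite{C15}. Centring at a nearby point of $\D$ and letting $R\to\infty$ gives a nonconstant entire minimizer on $\R^2$.

Let $u$ be any such minimizer. It also minimizes on $\R^3$, and it is of line type by Lemma \ref{dich}. Put
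\[
f=\frac{\lambda_3-\lambda_2}{\sqrt2},\qquad g=-\sqrt{\frac32}\,\lambda_1\ge\frac f{\sqrt3}.
\]
Use \eqref{est}, and Lemma \ref{tip} with $\eps=0$ and $R\to\infty$. After a rotation,
\[
n-n_0=O(\rho^{-3/4}),\qquad(f,g)-(f_\infty,1/2)=O(\rho^{-2}),
\]
with the corresponding bounds for derivatives. So $\widehat E(u)=\lim\big(E(u;D_R)-\kappa\log R\big)$ exists. By a cutoff, $u$ minimizes $\widehat E$ among maps with these asymptotics. Almost everywhere,
\begin{equation}\label{eig}
|\nabla u|^2\ge|\nabla f|^2+|\nabla g|^2+4f^2|\nabla n|^2 .
\end{equation}
With $\sigma=f^2$, the potential is
\[
W=-\frac A2(\sigma+g^2)-g\sigma+\frac{g^3}3+\frac\alpha4(\sigma+g^2)^2+\text{const}.
\]
Any map of the form \eqref{U} has energy density $\frac12(F'^2+G'^2+F^2/\rho^2)+W(F^2,G)$.

\noindent\textbf{Step 2. Truncation.} Let $I=[1/2,\infty)$ if $A\ge1$, and $I=[0,1/2]$ if $A<1$. For $g\in I$, the derivative $W_{\sigma g}=\alpha g-1$ is nonnegative in the first case and negative in the second. Replace $f$ by $\bar f=\min(f,f_\infty)$, and $g$ by its nearest point $\bar g$ in $I$. We check that $W$ does not increase.

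If $g\in I$, then $W_\sigma\ge0$ for $\sigma\ge3/4$. If $g\notin I$ and $\sigma\ge3/4$, the new value is $0$. In the remaining case, $W(\sigma,g)-W(\sigma,1/2)$ is affine in $\sigma$ and nonnegative at $\sigma=3/4$. It is also nonnegative at $\sigma=0$, because $W_g(0,g)=g(g+1)(\alpha g-A)$.

\noindent\textbf{Step 3. Radial symmetry.} Rearrange $f_\infty-\bar f$ and $|\bar g-1/2|$ decreasingly, and call the resulting profiles $F$ and $G$. By the sign of $W_{\sigma g}$, such a rearrangement does not increase $\int W$ \cite{CZR}.

Cut $(\bar f,\bar g,n)$ off to $(f_\infty,1/2,n_0)$ on $D_R\setminus D_{R/2}$, at a cost $o(1)$. The rearranged profiles $(F_R,G_R)$ converge uniformly to $(F,G)$. By \eqref{eig}, Lemma \ref{rearr} and the P\'olya--Szeg\H o inequality for $\bar g$,
\[
\widehat E(u)+o(1)\ge\widehat E(F_R,G_R)\ge\widehat E(u).
\]
So $(F,G)$ is a radial minimizer. It is analytic for $r>0$. Hence $F>0$, and almost everywhere $F'>0$ and $F'\ne F/r$.

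The deficit at levels below a fixed $t<f_\infty$ does not depend on $R$ for large $R$, so it vanishes. Thus $\delta=0$, and equality holds in the P\'olya--Szeg\H o inequality for $(t-\bar f)_+$. By \cite{BZ}, $\bar f=F(|x-x_0|)$ for some $x_0$.

Take $x_0=0$. On each circle about $0$ the director is non--orientable, so $4\int|n_\theta|^2d\theta\ge2\pi$. Therefore $\widehat E(u)$ is at least the mean over $\theta$ of $\widehat E(F,\bar g(\cdot,\theta))$, which is at least $\widehat E(u)$. Equality forces $n=n_0$, $\p_\theta\bar g=0$ and $(f,g)=(\bar f,\bar g)$. It also forces equality in \eqref{eig}, so $e_z$ is an eigenvector of $\lambda_1$. Thus $u$ has the form \eqref{U}. The radial equations and the strong maximum principle give $F'(0)>0$ and $G(0)>0$.

\noindent\textbf{Step 4. Uniqueness of the profile.} Any two profiles so obtained minimize $\widehat E$. Suppose that $A\ge1$. The Hessian of $W$ in the variables $(\sigma,g^2)$ has $W_{\sigma\sigma}>0$ and determinant
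\[
\frac{\alpha(\sigma+5g^2)-2g}{8g^3}>0\qquad\text{for }g\in I .
\]
So the energy is strictly convex in $(F^2,G^2)$, and the profile is unique. Compare \cite{INSZ}.

Suppose that $A<1$, so that $W_{\sigma g}<0$. The componentwise maximum and minimum of two minimizers are then minimizers, and hence analytic. Since the inequality $W_{\sigma g}<0$ is strict, we may assume that $F_1\ge F_2$ and $G_1\ge G_2$. The Pohozaev identity gives $\int W(U_i)=\kappa/2$. Testing the equation with $U_i$ gives
\[
E(U_i;D_R)=-\frac12\int_{D_R}\big(W(U_i)+H(U_i)\big)+o(1),
\]
where $H(Q)=Q\cdot\nabla W-3W=\frac A2|Q|^2+\frac\alpha4|Q|^4+\text{const}$. Hence $\int\big(H(U_1)-H(U_2)\big)=0$. As $H$ increases strictly with $|Q|$, we get $U_1=U_2$. \qed

\section{Excess--decay estimate}

Let $Q$ be of line type, with $0\in\D$. Define
\[
\mathscr E(R)=\inf\bigg\{\Big(\frac1R\int_{B_R}|\p_eQ|^2\Big)^{1/2}+\sup_{B_R\cap\{\dist(\cdot,l)\ge R/100\}}\big|Q[n]-Q[n_*]\big|\bigg\}.
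\]
The infimum is over planar fields $n_*$ whose axis $l$ meets $B_{R/100}$, and $e$ is the direction of $l$.

\subsection{Comparison on a spindle}

Let $U_*$ be a straight disclination with director $n_*$ and direction $e$. Let $p,q$ be points of its axis. In this subsection $\rho$ is the distance to that axis. Between the normal planes at $p$ and $q$, let $s$ be the distance to the nearer plane. For large $M\ll|p-q|$ put
\[
\Sigma=\{s\le\rho\le2s\}\setminus\big(B_M(p)\cup B_M(q)\big),\qquad\Omega=\{\rho<s\}\setminus\big(B_{2M}(p)\cup B_{2M}(q)\big).
\]

\begin{lem}\label{swap}
Suppose that $d\gtrsim\rho$ on $\Sigma$, and that $n$ is non--orientable there. Then
\[
\int_\Omega|\p_eQ|^2\lesssim\int_\Sigma\Big(|\nabla(n-n_*)|^2+\frac{|n-n_*|^2}{\rho^2}\Big)+\frac1M+\mathscr T .
\]
Here $\mathscr T\le M\log M$. For fixed $M$, we have $\mathscr T\to0$ if $Q-U_*\to0$ in $C^1\big(B_{3M}(p)\cup B_{3M}(q)\big)$.
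\end{lem}
\begin{proof}[\bf Proof]
Let $\eta$ pass from $1$ on the inner side of $\Sigma$ to $0$ on its outer side, with $|\nabla\eta|\lesssim1/\rho$. Put $w=n-n_*$. We build $Q_1$, equal to $U_*$ inside and to $Q$ outside, and $Q_2$, equal to $Q$ inside and to $U_*$ outside. On $\Sigma$ we use the directors
\[
n_1=\Pi\big(n_*+(1-\eta)w\big),\qquad n_2=\Pi(n_*+\eta w),
\]
and we interpolate the normal parts $\nu$ linearly.

By \eqref{est}, the normal parts change the energies by $\lesssim\int_\Sigma\rho^{-4}\lesssim1/M$, apart from terms absorbed below. Where $|w|\le1/2$, the terms linear in $w$ cancel in $|\nabla n_1|^2+|\nabla n_2|^2-|\nabla n|^2-|\nabla n_*|^2$. So this quantity is $\lesssim|\nabla w|^2+|w|^2/\rho^2$. Where $|w|>1/2$, its integral obeys the same bound by Lemma \ref{proj}.

Near $p$ and $q$, extend $Q_i$ homogeneously from a suitable sphere of radius in $(M,2M)$. This costs at most a constant times the energy in the annulus, which \eqref{growth} and the bound above control. If $Q-U_*\to0$ there, a cutoff to $U_*$ instead changes the total by $o(1)$.

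So $E(Q_1)+E(Q_2)-E(Q)-E(U_*)$ is bounded by the right--hand side of the lemma. Minimality of $Q$ gives $E(Q_1)\ge E(Q)$. Minimality of $U_*$ on each normal plane gives $E(Q_2)\ge E(U_*)+\frac12\int|\p_eQ_2|^2$. Finally $Q_2=Q$ on $\Omega$.
\end{proof}

\subsection{Smallness of the excess}

\begin{lem}\label{small}
$\mathscr E(R)\to0$ as $R\to\infty$.
\end{lem}
\begin{proof}[\bf Proof]
Along a subsequence we may assume that the blow--down is $n_0$. Let $k(z)$ be the integral of $|\p_zQ|^2$ over the horizontal slice of $B_{20R}$ at height $z$. By Proposition \ref{blow}(1), $\int k=o(R\log R)$. So there are heights in $[2R,3R]$ and in $[-3R,-2R]$ where the maximal function of $k$ is $o(\log R)$. By non--orientability, these two planes contain points $p,q\in\D$ at distance $o(R)$ from $l_z$.

For $\sqrt R\le r\le10R$ we have $X(p,r)^2+X(q,r)^2=o(\log r)$. By Lemma \ref{flat} and Proposition \ref{blow}(1), all blow--downs at these points and scales have a vertical axis. So Lemma \ref{swap} applies with $M=\sqrt R$, and with a field $n_*$ which has axis $pq$ and blows down to $n_0$. Its integrand is $\lesssim\rho^{-2}$ on $\Sigma$. For each $\delta>0$, it is $o(R^{-2})$ at distance at least $\delta R$ from $p$ and $q$. Hence $\int_{B_R}|\p_eQ|^2=o(R)$.
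\end{proof}

\subsection{Decay of the excess}

\begin{prop}\label{decay}
There is $\beta\in(0,1)$ such that $\mathscr E(\beta R)\le\frac12\mathscr E(R)+o(R^{-1/2})$ as $R\to\infty$.
\end{prop}
\begin{proof}[\bf Proof]
Fix a small $\beta$ and suppose that the claim fails. Then for some $c_*>0$, and along a sequence $R\to\infty$,
\begin{equation}\label{contra}
\mathscr E(\beta R)\ge\eps/2,\qquad\text{where }\eps:=\mathscr E(R)+c_*R^{-1/2}\to0 .
\end{equation}
Rescale by $R$. Choose coordinates in which an almost optimal planar field is $n_0$. By Lemma \ref{flat}, this moves the centre of the ball by $o(1)$. By \eqref{est} and interior estimates, $n-n_0=O(\eps)$ in $C^1_{\rm loc}(B_1\cap\{\rho>1/100\})$.

\noindent\textbf{Step 1. Choice of the end points.} As in Lemma \ref{small}, choose $p,q\in\D$ at heights in $[2\beta,3\beta]$ and $[-3\beta,-2\beta]$, such that $X(p,r)+X(q,r)\le C_\beta\eps$ for all $r\le1/2$. Their horizontal parts $p',q'$ tend to $0$.

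Apply Lemma \ref{tip} at $p$ with outer radius $1/16$. For $r=1/32$ and $r=1/16$, direct computation gives
\[
y(r)=\Big(\frac{\sqrt\pi}2+o(1)\Big)\frac{|p'|}r+O(\eps).
\]
Since $R^{-3/4}=o(\eps)$, inequality \eqref{y} forces $|p'|\le C_\beta\eps$. Hence $y(1/16)\le C_\beta\eps$. Now sum \eqref{dev} over dyadic scales. On the cone of Lemma \ref{tip} at $p$, at distance $r\gtrsim M_0/R$ from $p$,
\begin{equation}\label{sum}
|n-n_0(\cdot-p)|+r\big|\nabla\big(n-n_0(\cdot-p)\big)\big|\le C_\beta\big(\eps|\log r|+(Rr)^{-3/4}\big).
\end{equation}
The same holds at $q$.

\noindent\textbf{Step 2. The linearized limit.} Use \eqref{sum} on one horizontal plane, obtained from Step 1 with a fixed numerical value of $\beta$. Use also $\p_zn=O(\eps)$ locally off $l_z$. A subsequence of $(n-n_0)/\eps$ then converges smoothly in $B_{1/2}\setminus l_z$ to a field $w=am_0+be_z$, with
\[
\Delta a=0,\qquad\Delta b+\frac b{4\rho^2}=0,\qquad\|w\|_{L^2}+\|\p_zw\|_{L^2}\le C .
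\]
Here $C$ does not depend on $\beta$. On each circle, split $w=c(\rho,z)\times n_0+w^\perp$ along the kernel of \eqref{index}.

The norm $N=\|w^\perp\|_{L^2(d\theta)}$ satisfies $\Delta N\ge N/\rho^2$. So $N/\rho$, regarded as an axially symmetric function on $\R^4\times\R$, is subharmonic off the axis and lies in $L^2$. A line in $\R^5$ is removable for such functions. Hence $N\le C\rho$ in $B_{1/4}$.

Next, test \eqref{noether} with a function $\eta(\rho,z)$ such that $\p_\rho\eta=0$ near $l_z$. For small $\delta$, only $\p_zQ$ enters on the tube $\rho<\delta$, and the tube contributes $O(\delta\eps)$. Off the tube we use \eqref{est} and the identity
\[
\int n_0\times w\,d\theta=\pi\operatorname{diag}(1,1,2)\,c .
\]
Divide by $\eps$, pass to the limit, and let $\delta\to0$. We obtain $\int\nabla c\cdot\nabla\eta=0$, that is, $\int c\,\Delta\eta=0$. These $\eta$ are dense in $H^2$ among axially symmetric test functions. So $c$ is harmonic across $l_z$. With $c_0=c(0)$, interior estimates give
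\begin{equation}\label{lin}
|w-c_0\times n_0|+\rho|\nabla(w-c_0\times n_0)|\le C|x|\qquad\text{in }B_{1/8}\setminus l_z .
\end{equation}

\noindent\textbf{Step 3. Position of the chord.} Let $p'/\eps\to\widehat p$. By \eqref{y}, the field $\rho\,\p_\rho w-\widehat p\cdot\nabla n_0$ stays bounded in $L^2(d\theta)$ as $\rho\to0$ on the limiting plane of $p$. The first term is bounded by \eqref{lin}, and the second has size $|\widehat p|/\rho$. So $p'=o(\eps)$. In the same way $q'=o(\eps)$.

Move $l_z$ onto the line $pq$ by a rigid motion within $o(\eps)$ of the identity. Rotate the target by $\exp(\eps\,c_0\times)$. Let $U_*$ and $n_*$ be the resulting images of $U$ and $n_0$.

\noindent\textbf{Step 4. Completion of the proof.} Apply Lemma \ref{swap} in the original variables, and divide by $R$. By \eqref{lin}, the part of $\Sigma$ at rescaled distance more than $\delta$ from $p$ and $q$ contributes at most $(C\beta^3+o(1))\eps^2$. By \eqref{sum}, the rest contributes at most $C_\beta(\eps^2\delta\log^2\delta+R^{-1}M^{-1/2})$. Recall that $R^{-1}\le\eps^2/c_*^2$.

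We claim that $\mathscr T/R=o(\eps^2)$ for fixed $M$. This is clear if $R\eps^2\to\infty$. Otherwise, along a subsequence, $\eps\log R\to0$. The unscaled translates $Q(p+\cdot)$ then subconverge smoothly to a $z$--independent entire minimizer with $0\in\D$. Comparison on long cylinders shows that it minimizes on $\R^2$. By \eqref{sum}, its director is $n_0+O(\rho^{-3/4})$. So it equals $U$ by Proposition \ref{planar}. The same holds at $q$, and therefore $\mathscr T\to0$.

Let $R\to\infty$, and then $\delta\to0$ and $M\to\infty$. We obtain
\[
\limsup\ \eps^{-2}R^{-1}\int_{B_{\beta R}}|\p_eQ|^2\le C\beta^3 .
\]
Together with \eqref{lin}, this gives $\limsup\mathscr E(\beta R)/\eps\le C\beta$, with $C$ independent of $\beta$. For small $\beta$ this contradicts \eqref{contra}.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[\bf Proof of Theorem \ref{main}]
By Lemma \ref{dich} we may assume that $Q$ is of line type. Iterate Proposition \ref{decay} towards large radii, and use Lemma \ref{small}. This gives $\mathscr E(R)=o(R^{-1/2})$. Hence $\int_{B_R}|\p_{e_R}Q|^2\to0$ for suitable unit vectors $e_R$. Any limit $e$ of these vectors satisfies $\p_eQ\equiv0$. So $Q$ is a nonconstant entire minimizer on $e^\perp$, and Proposition \ref{planar} applies. The converse follows from the same proposition by slicing.
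\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{local}]
We first show that $\operatorname{diam}\D$ is bounded over all point cores. If not, rescale a sequence of them by these diameters. The limit is a minimizing harmonic map whose energy ratio is at most $12\pi$ on every ball. By Proposition \ref{blow}(3) it has two singular points, each of density $12\pi$. By monotonicity it is homogeneous about both, which contradicts the isolation of singular points. Let $D_0-1$ bound these diameters.

Suppose that the theorem fails for some $\delta$ along radii tending to infinity. The Keller--Osserman bound is interior. So the translates $Q(p+\cdot)$ subconverge smoothly to an entire minimizer with $0\in\D$. If it is a point core, then (2) holds eventually.

Otherwise it is a straight disclination. Near its axis $\lambda_1$ is simple, and $\D$ is the zero set of the traceless part of $Q$ on the complementary eigenplane. This $\R^2$--valued analytic map vanishes transversally, because $F'(0)>0$. Since also $G>0$, (1) holds eventually. Both cases give a contradiction.
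\end{proof}

\section*{Appendix}
\addcontentsline{toc}{section}{Appendix}

\subsection*{A.1\quad Proof of \eqref{growth}}

Write $E(R)=E(Q;B_R(p))$. Fix a large $N$, and let $h=R/N\ge2$. Rotating a fixed grid, divide $\p B_R$ into $O(N^2)$ cells of size $h$ whose $1$--skeleton carries energy $e_1\lesssim E'(R)/h$. Extend the grid radially through $B_R\setminus B_{R-h}$. Our competitor is a constant of $\mathscr N$ in $B_{R-h}$.

Cut the outer skeleton into segments of about unit length. On segments where $Q$ stays near $\mathscr N$, project it to $\mathscr N$. Each other segment carries a fixed amount of potential energy, because $Q$ is Lipschitz, and on it we use a geodesic. This gives an $\mathscr N$--valued map $\gamma$ on the skeleton with $\int|\gamma'|^2+|\gamma-Q|^2\lesssim e_1$.

On each lateral face, pass linearly from $Q$ to $\gamma$ in a strip of unit width. Continue along the radial edges by geodesics. The rest of the face has an $\mathscr N$--valued boundary loop, with some energy $e_f$. By Lemma \ref{proj} we join this loop, across an annulus, to a constant or to a planar loop at a cost $\lesssim he_f+1$. The remaining disk costs $\lesssim\log h$.

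Finally, extend homogeneously into each three--dimensional cell. Minimality gives
\[
E(R)\le\frac CN\,RE'(R)+C_N\,R\log R .
\]
Choose $N$ with $C/N\le1/4$. Then $(R^{-4}E)'\ge-4C_NR^{-4}\log R$. Since $E(R)\lesssim R^3$, integrating to infinity gives \eqref{growth}.

\subsection*{A.2\quad The set $\Gamma$ is empty or a line}

Suppose that $\Gamma\ne\emptyset$. By \eqref{growth} it has linear growth. A tangent cone of $\Gamma$ at infinity is again a limit of the same kind, by a diagonal argument. If this cone has two rays, then $\Gamma$ is a line, by the monotonicity formula for stationary varifolds. So it suffices to exclude cones with at least four rays. We use a surgery as in \cite{CFW}.

Take two rays forming the smallest angle, with unit points $y_1$ and $y_2$. Replace $[0,y_1]\cup[0,y_2]$ by $[y_1,y_2]$. This gives a strictly shorter network $\Gamma'$. Remove from $B_2$ the $\delta$--balls about $0,y_1,y_2$ and the $\delta^2$--tubes about $\Gamma'$. Call the rest $\Omega$.

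Keep $\widetilde Q_j$ outside $B_2$ and in the tubes about $\Gamma\cap\Gamma'$. Adjust the radii so that the boundaries of these regions avoid the singular points of $n$. In the tube about the chord use $\min(R_j\rho,1)\,Q[n_0]$, in coordinates adapted to the chord. The directors so prescribed on $\p\Omega$ converge smoothly. Their monodromy is the linking number with $\Gamma'$ modulo $2$.

A rank three bundle over $\overline\Omega$ has a unit section. So we may extend these directors to $\Omega$ as vector fields and apply Lemma \ref{proj}. We cut off the normal parts, which are $O(R_j^{-2})$. The energy in $\Omega$ is then bounded in $j$. Homogeneous extension from suitable spheres of radius in $(\delta,2\delta)$ fills the three balls at a cost $\lesssim\delta\log R_j$. Minimality gives
\[
\mathscr H^1(\Gamma\cap B_2)\le\mathscr H^1(\Gamma'\cap B_2)+C\delta,
\]
which is false for small $\delta$.

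\subsection*{A.3\quad Proof of the second claim in Lemma \ref{surplus}}

Let $n'$ have finite surplus and equal $n$ outside a ball, which we take to be $B_1$. Fix large $N$ and $M$, and let $\delta\to0$. We join $n$ on $\{\rho<\delta\}$ to $n'$ on $\{\rho>N\delta\}$.

Cut the shell $\{\delta<\rho<N\delta,\ |z|<2\}$ into boxes of height $M\delta$. The total surplus $s_\delta$ of $n$ and $n'$ in the shell tends to $0$. Call a box good if it carries at most $\delta\sqrt{s_\delta}$ of this surplus. There are $o(1/\delta)$ other boxes. On a good box rescaled by $\delta$, the fields $n$ and $n'$ are within $o(1)$ in $H^1$ of some $On_0$ and $O'n_0$, with $O,O'\in SO(3)$.

By default, interpolate linearly in $\rho$ between $n$ and $n'$. In a good box use instead $O(\rho)n_0$ for $2\delta<\rho<N\delta/2$. Here $O(\rho)$ is a shortest geodesic from $O$ to $O'$, parametrized by $\log\rho$. Join this field linearly to $n$ and $n'$ on the two sides. Join it to the default in layers of height $\delta$ at the top and the bottom. Then apply Lemma \ref{proj}.

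A good box carries surplus at most $CM\delta/\log N+C_N\delta+o(\delta)$. The other boxes carry $o(1)$ in total. The new field differs from $n$ only on a compact subset of $\R^3\setminus l_z$. Hence
\[
S(n;B_3)\le S(n';B_3)+\frac C{\log N}+\frac{C_N}M .
\]
Let $M\to\infty$ and then $N\to\infty$.

\end{document}
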